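\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfq}{{\sf q}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\II}{{\rm II}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\bRic}{\mathbf{Ric}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\erfc}{erfc}

\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
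\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Second variation and heat content on RCD spaces]{Second variation of the perimeter and heat content asymptotics on \texorpdfstring{$\RCD(K,N)$}{RCD(K,N)} spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in an $\RCD(K,N)$ space, the boundary of a perimeter minimizer, of a set of prescribed Lipschitz mean curvature, or of a bounded isoperimetric set has a locally square integrable second fundamental form. It satisfies the stability inequality with the Riemannian constants, and its mean curvature in the sense of Ketterer is the variational one. We deduce a splitting theorem of Schoen--Yau type, and the expansion of the heat content up to $O(t^{3/2})$, with a sharp lower bound for the term of order $t^{3/2}$. The space may be collapsed, and no ball condition is imposed on the boundary.
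\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Our purpose is to construct the second fundamental form of minimizing boundaries in $\RCD(K,N)$ spaces, and to extend two classical formulas in which it appears. We first recall them for a smooth bounded open set $\Omega$ in a Riemannian manifold. Let $\sigma$ be the surface measure of $\partial\Omega$, $\nu$ the inner normal, $\II$ the second fundamental form and $H=\tr\II$, with $H>0$ for Euclidean balls. If $\Omega$ is isoperimetric, the second variation of the perimeter gives the \emph{stability inequality}
\begin{equation}\label{eq:smoothstab}
\int_{\partial\Omega}\big(|\II|^2+{\rm Ric}(\nu,\nu)\big)\phi^2\dd\sigma\le\int_{\partial\Omega}|\nabla\phi|^2\dd\sigma
\end{equation}
for all $\phi$ with zero mean. On an area minimizing boundary it holds for all compactly supported $\phi$. The second formula concerns the \emph{heat content} $Q_\Omega(t)=\int_\Omega u_t$, where $u_t$ is the Dirichlet heat flow of $\chi_\Omega$. By \cite{vdBLG,vdBG},
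\begin{equation}\label{eq:smoothheat}
Q_\Omega(t)={\rm Vol}(\Omega)-\sqrt{\frac{4t}{\pi}}\,\sigma(\partial\Omega)+\frac t2\int H\dd\sigma+\frac{t^{3/2}}{6\sqrt\pi}\int\big(2|\II|^2+2{\rm Ric}(\nu,\nu)-H^2\big)\dd\sigma+O(t^2).
\end{equation}

\subsubsection*{Curvature of boundaries in \texorpdfstring{$\RCD$}{RCD} spaces}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space with $1<N<\infty$. For an open set $\Omega$, let $\delta$ be the signed distance from $\partial\Omega$, positive in $\Omega$. Caputo and Rossi \cite{CR} proposed the heat content as a way of detecting the curvature of $\partial\Omega$ in this setting. They studied the first two terms of \eqref{eq:smoothheat}, and expected the next one to involve the mean curvature of Ketterer \cite{Ket}. Their main hypothesis, the measured interior geodesic condition, asks that almost all of $\{0<\delta<\epsilon\}$ be covered by normal geodesics of length $\epsilon$. By compactness, every point of this layer is then interior to a geodesic. Hence no set with nonempty boundary satisfies the condition on a convex surface with dense conical points \cite{OS}. In a general space one must allow the cut locus, and the singular part of $\bD\delta$, to accumulate at the boundary.

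Natural hypersurfaces in a general space come from variational problems. Mondino and Semola \cite{MS} proved a sharp bound on $\bD\delta$ for perimeter minimizers in noncollapsed spaces, extended to collapsed spaces in \cite{GMS}. Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS} proved the analogous bound for isoperimetric sets in noncollapsed spaces. These bounds control the perimeter of equidistant sets. They replace \eqref{eq:smoothstab} when $\phi$ is constant and the traceless part of $\II$ is dropped. To our knowledge, neither the tensor $\II$ nor the inequality for general $\phi$ has been obtained before, even in Ricci limit spaces.

\subsubsection*{Minimizing boundaries and main results}
If $F\triangle\Omega$ is bounded, $\Per(F)-\Per(\Omega)$ denotes the difference of the perimeters in a bounded open neighborhood of $\overline{F\triangle\Omega}$.

\begin{definition}[Minimizers]\label{def:min}
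Let $U\subset\X$ be open and let $\Omega$ have locally finite perimeter. We call $\Omega$ a \emph{minimizer} in $U$ in either of the following cases.
\begin{itemize}
\item[(P)] There is $H\in\Lip(\X)$ such that $\Per(F)-\Per(\Omega)\ge\int(\chi_F-\chi_\Omega)H\dd\mm$ whenever $F\triangle\Omega\Subset U$.
\item[(I)] $U=\X$, $\Omega$ is bounded, and $\Per(F)\ge\Per(\Omega)$ whenever $\mm(F)=\mm(\Omega)$.
\end{itemize}
We use the open representative of Section \ref{sec:density} and put $\Sigma=\partial\Omega\cap U$, $\sigma=\Per(\Omega,\cdot)|_U$. We assume that $\Sigma\ne\emptyset$ and, in case (I), that $\Sigma$ is not a single point.
\end{definition}

Perimeter minimizers are the case $H=0$ of (P). If $\X$ is compact, every set $E$ of positive finite perimeter is a limit, in measure and in perimeter, of sets of type (P). It suffices to minimize $\Per(F)-\lambda\int_F(2\chi-1)\dd\mm$, with $\lambda$ large and $\chi$ Lipschitz and close to $\chi_E$ in $L^1$.

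\begin{theorem}[Mean curvature]\label{thm:H}
Let $\Omega$ be a minimizer in $U$. For $\sigma$-a.e.\ $x$ there is a unique maximal unit speed geodesic $\gamma_x\colon I_x\to\X$ with $\gamma_x(0)=x$ and $\delta(\gamma_x(s))=s$. For every compact $A\subset\Sigma$ there is $C$ such that
\begin{equation}\label{eq:reach}
\sigma\big(\{x\in A: [-r,r]\not\subset I_x\}\big)\le Cr^2\qquad\text{for all }r>0.
\end{equation}
Near $\Sigma$ we have $\mm=\int_\Sigma(\gamma_x)_\#(J_x(s)\dd s)\dd\sigma(x)$, where for $\sigma$-a.e.\ $x$
\[
J_x(0)=1,\qquad J_x'(0)=-H(x).
\]
Here $H$ is the prescribed function in case {\rm(P)}, and a uniquely determined constant in case {\rm(I)}.
\end{theorem}

Thus the surface measure of \cite{Ket} is the perimeter, and the inner and outer mean curvatures of \cite{Ket} both equal $H$. Moreover, \eqref{eq:reach} shows that the geodesic condition of \cite{CR} fails only on a set of measure $O(\epsilon^3)$, locally.

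Let $\V$ be the space of bounded vector fields of class $H^{1,2}_H$ with compact support in $U$. They have traces on $\Sigma$, and $V\in\V$ is \emph{tangent} if $\la V,\nu\ra=0$ $\sigma$-a.e. We write $\bRic$ for Gigli's measure valued Ricci tensor and $\lip_a$ for the asymptotic Lipschitz constant; see Section \ref{sec:prel}. We also put
\[
\partial_\nu H(x)=\limsup_{s\to0}\frac{H(\gamma_x(s))-H(x)}{s},
\]
which vanishes when $H$ is constant. The following is our main result.

\begin{theorem}[Second fundamental form and stability]\label{thm:main}
Let $\Omega$ be a minimizer in $U$.
\begin{enumerate}
\item The traces of the tangent fields are dense in $\nu^\perp$. There are unique symmetric $2$-tensors $\II^+,\II^-$ on $\nu^\perp$, of class $L^2_{loc}(\sigma)$, such that for every tangent $V\in\V$
\begin{equation}\label{eq:defII}
\int_\Sigma\II^\pm(V,V)\dd\sigma=\lim_{r\to0}\frac1r\int_{\{0<\pm\delta<r\}}\la\nabla_VV,\nabla\delta\ra\dd\mm .
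\end{equation}
They satisfy $\II^+\ge\II^-$ and the Reilly formula
\begin{equation}\label{eq:reilly}
\int_\Sigma\II^+(V,V)\dd\sigma=\int_\Omega\big(|{\rm d}V^\flat|^2+(\dive V)^2-|\nabla V|^2\big)\dd\mm-\bRic(V,V)(\Omega).
\end{equation}
\item If $\mm=\mathcal H^N$, then $\II^+=\II^-$ and $\tr\II^\pm=H$.
\item Put $\Lambda^\pm=\max\{|\II^\pm|^2,H^2/(N-1)\}$. For every compactly supported Lipschitz function $\phi\colon\Sigma\to\R$, with $\int\phi\dd\sigma=0$ in case {\rm(I)},
\begin{equation}\label{eq:stab}
\int_\Sigma\Big(\Lambda^+(\phi^+)^2+\Lambda^-(\phi^-)^2+(K-\partial_\nu H)\phi^2\Big)\dd\sigma\le\int_\Sigma(\lip_a\phi)^2\dd\sigma .
\end{equation}
\end{enumerate}
\end{theorem}

For minimal and isoperimetric boundaries in noncollapsed spaces, \eqref{eq:stab} is exactly \eqref{eq:smoothstab} with $K$ in place of ${\rm Ric}(\nu,\nu)$. In collapsed spaces $\II^+$ and $\II^-$ can differ (Example \ref{ex:two}). The same curvatures appear in the heat content.

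\begin{theorem}[Heat content asymptotics]\label{thm:heat}
Let $\Omega$ be a bounded minimizer in $U$, with $\partial\Omega\subset U$. Then
\[
Q_\Omega(t)=\mm(\Omega)-\sqrt{\frac{4t}{\pi}}\Per(\Omega)+\frac t2\int_\Sigma H\dd\sigma+t^{3/2}\varrho(t),
\]
where $\varrho$ is bounded as $t\to0$ and
\[
\liminf_{t\to0}\varrho(t)\ge\frac1{6\sqrt\pi}\int_\Sigma\big(2\Lambda^++2K-H^2\big)\dd\sigma .
\]
\end{theorem}

By \eqref{eq:smoothheat}, equality holds for smooth sets in manifolds with ${\rm Ric}=K$. Finally, we record two geometric consequences.

\begin{corollary}\label{cor:app}
\leavevmode
\begin{enumerate}
\item In case {\rm(I)}, $\big(K+\frac{H^2}{N-1}\big)\int\phi^2\dd\sigma\le\int(\lip_a\phi)^2\dd\sigma$ for every $\phi\in\Lip(\Sigma)$ with zero mean. If $K+\frac{H^2}{N-1}>0$, then $\partial\Omega$ is connected.
\item Let $K=0$, and suppose that $\mm(B_R(o))\le CR^3$ for some $o$ and all $R\ge1$, as is the case if $N\le3$. If $\Omega$ satisfies {\rm(P)} with $U=\X$ and $H=0$, then $\X$ is a product $\R\times{\rm Y}$ in which $\Omega=(0,\infty)\times{\rm Y}$.
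\end{enumerate}
\end{corollary}

For manifolds, statements like (2) go back to \cite{SY,AR}; see also \cite{CuM}.

\subsubsection*{Strategy of the proof}
We use minimality twice, in opposite directions. First, it gives a Laplacian comparison for $\delta$, and therefore $J_x(s)\le\exp(-H(x)s-Ks^2/2)$. The method for this step is that of \cite{MS,APPS}, which builds on \cite{CC,Pet}. We include a proof since we need variable $H$ and collapsed spaces. Second, we compare $\Omega$ with $\{\delta>r\phi\}$. This shows that the \emph{deficit} in the previous inequality is $O(s^2)$ on average, with a sharp constant. The deficit also counts the rays that end at the cut locus, so the singular part of $\bD\delta$ is controlled.

We then smooth $\delta$ with the heat flow and integrate Bochner's inequality along the rays, in the spirit of Colding and Naber \cite{CN}. This bounds the Hessian of the smoothed distance by the deficit, and shows that $\nu$ is the trace of a Sobolev vector field. The limit \eqref{eq:defII} exists because $\bRic$ is a measure. The link between $\bRic$ and the second fundamental form was observed for smooth manifolds with boundary by Han \cite{Han20}. For the heat content we compare $u_t$ with the half-line solution composed with $\delta$, as in Savo's method \cite{Savo,CR}.

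\subsubsection*{Final comments}
The proofs use minimality in an essential way, and we obtain nothing for hypersurfaces that are only stationary. The Ricci curvature enters \eqref{eq:stab} through its lower bound. We do not claim that $\varrho(t)$ has a limit.

\subsection*{Structure of the paper}
Section \ref{sec:prel} lists the known results that we use. In Section \ref{sec:normal} we construct normal coordinates around $\Sigma$. Section \ref{sec:var} estimates the deficit and proves Theorem \ref{thm:H}. Parts (1) and (2) of Theorem \ref{thm:main} are proved in Section \ref{sec:II}, and part (3) and Corollary \ref{cor:app} in Section \ref{sec:stab}. Theorem \ref{thm:heat} is proved in Section \ref{sec:heat}.

\section{Preliminaries}\label{sec:prel}
We assume $\supp\mm=\X$. The space is proper, geodesic and non-branching \cite{Deng}, and $|\nabla f|=\lip f$ a.e.\ for Lipschitz $f$ \cite{Ch}. The function $\lip_af(x)=\lim_{r\to0}\Lip(f|_{B_r(x)})$ is upper semicontinuous. The Laplacian $\bD f$ acts on compactly supported Lipschitz functions by $\xi\mapsto-\int\la\nabla f,\nabla\xi\ra\dd\mm$. A \emph{good cut-off} is a compactly supported Lipschitz function with values in $[0,1]$ and bounded Laplacian. It can be chosen equal to $1$ near a given compact set and supported in a given neighborhood of it \cite[Lem.\ 6.7]{AMS}.

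Constants $C,c>0$ may depend on $\X$, $\Omega$, and the compact sets and test objects that have been fixed. They do not depend on the parameters $r,s,t,\epsilon$.

\subsection{The heat flow}
Let $P_t$ be the heat semigroup and $p_t$ its kernel. The Gaussian bounds of \cite{JLZ} give, for $t\le1$ and $\rho>0$,
\begin{equation}\label{eq:gauss}
P_t\chi_{\X\setminus B_\rho(x)}(x)\le Ce^{-\rho/\sqrt t},\qquad p_t(x,\cdot)\ge\frac{c}{\mm(B_{\sqrt t}(x))}\quad\text{on }B_{\sqrt t}(x).
\end{equation}
In particular $|P_tf-f|\le C\sqrt t\Lip f$. We have $|\nabla P_tf|\le e^{-Kt}P_t|\nabla f|$ by \cite{Sav}. Hence $\Lip(P_tf)\le e^{-Kt}\Lip f$ and, by relaxation, $|\nabla P_tf|\le e^{-Kt}P_t|Df|$ for bounded $f\in BV$. The improved Bochner inequality \cite{Sav}, \cite[Thm.\ 3.3.8]{Gig}, applied to $s\mapsto e^{-2Ks}P_s|\nabla P_{t-s}f|^2$, gives
\begin{equation}\label{eq:bochner}
|\nabla P_tf|^2+2\int_0^te^{-2Ks}P_s\big(|\Hess P_{t-s}f|^2\big)\dd s\le e^{-2Kt}P_t|\nabla f|^2\qquad\text{for }f\in\Lip_c(\X).
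\end{equation}
Tensors carry the Hilbert--Schmidt norm.

\subsection{Sobolev vector fields and their traces}
We follow \cite[Sec.\ 3]{Gig}. The space $H^{1,2}_H$ is the closure of the test vector fields in the norm with square $\int|V|^2+|{\rm d}V^\flat|^2+(\dive V)^2\dd\mm$. Its elements have a covariant derivative in $L^2$. If $V,W\in\V$ and $w\in W^{1,2}\cap L^\infty$, then $\la V,W\ra\in W^{1,2}\cap L^\infty$ and $wV\in\V$, with the usual Leibniz rules. Put
\[
\mathcal E(V)=|{\rm d}V^\flat|^2+(\dive V)^2-|\nabla V|^2 .
\]
By \cite[Sec.\ 3.6]{Gig}, $\bRic(V,W)$ is a finite measure, symmetric and bilinear over test functions, with $\bRic(V,V)\ge K|V|^2\mm$ and $\bRic(V,V)(\X)=\int\mathcal E(V)\dd\mm$. Polarize the last identity and apply it to $\theta V$ and $V$. This gives
\begin{equation}\label{eq:ric}
\int\la\nabla\theta,\nabla_VV-V\dive V\ra\dd\mm=\int\theta\,\mathcal E(V)\dd\mm-\int\theta\dd\bRic(V,V)\qquad\text{for }V\in\V,
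\end{equation}
first for test functions $\theta$ and then, by approximation, for all bounded Lipschitz $\theta$.

The perimeter does not charge sets of zero capacity \cite{BPS1}. So Sobolev functions are defined $\sigma$-a.e.\ through their quasi-continuous representatives. The completion of $\V$ for the scalar product $\int\la V,W\ra\dd\sigma$ is the tangent module over $\Sigma$ of \cite{BPS1}. The inner normal $\nu$ is the unit field, locally in this module, for which $\int_\Omega\dive V\dd\mm=-\int\la V,\nu\ra\dd\sigma$. If $\mm=\mathcal H^N$, the module has dimension $N$, by the existence of good coordinates at $\sigma$-a.e.\ point \cite{BPS2}. In that case we also have $\tr\Hess=\Delta$ \cite{Han18}.

\subsection{One-dimensional localization}\label{sec:loc}
A \emph{foot} of $y$ is a point of $\partial\Omega$ nearest to $y$. For a.e.\ $y$ it is unique, and we denote it by $\pi(y)$. We use the following results of \cite[Thm.\ 3.6 and Sec.\ 4]{CM}; see also \cite[Sec.\ 4]{CR}. On $\X\setminus\partial\Omega$,
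\[
\mm=\int_Q(\gamma_\alpha)_\#(h_\alpha\dd s)\dd\sfq(\alpha).
\]
The \emph{rays} $\gamma_\alpha\colon I_\alpha\to\X$ are distinct maximal unit speed geodesics with $\delta(\gamma_\alpha(s))=s$, defined on closed intervals containing $0$. For $\sfq$-a.e.\ $\alpha$, the density $h_\alpha$ is continuous on $I_\alpha$ and positive in the interior, where in the sense of distributions
\begin{equation}\label{eq:CD}
(\log h_\alpha)''+\frac{((\log h_\alpha)')^2}{N-1}\le-K .
\end{equation}
For Lipschitz $f$ we have $\la\nabla f,\nabla\delta\ra\circ\gamma_\alpha=(f\circ\gamma_\alpha)'$ a.e. On $\X\setminus\partial\Omega$, $\bD\delta$ is locally a measure, whose absolutely continuous part has density $(\log h_\alpha)'$. Locally in $\Omega$ it is bounded above by a multiple of $\mm$.

\subsection{Density estimates}\label{sec:density}
A minimizer agrees a.e.\ in $U$ with an open set, still denoted by $\Omega$, that has the following property. For every compact $A\subset\Sigma$, all $x\in A$ and all small $r$,
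\begin{equation}\label{eq:density}
\min\{\mm(B_r(x)\cap\Omega),\mm(B_r(x)\setminus\Omega)\}\ge c\,\mm(B_r(x)).
\end{equation}
In case (I) this is proved in \cite{APPV}. In case (P), the local Sobolev inequality absorbs the volume term in small balls, so $\Omega$ is locally a quasiminimizer and \cite{KKLS} applies. It follows that $\mm(\Sigma)=0$ and that $\Sigma$ is the support of $\sigma$ in $U$.

We replace $U$ by $\{y:2|\delta(y)|<\sfd(y,\X\setminus U)\}$. This changes neither $\Sigma$ nor the content of the theorems, since by \eqref{eq:ric} the right side of \eqref{eq:reilly} depends only on $V$ near $\Sigma$. Now every geodesic from a point of $U$ to one of its feet lies in $U$. The feet of a compact subset of $U$ form a compact subset of $\Sigma$. All local arguments below are symmetric under the exchange of $(\Omega,\delta,H)$ with $(\Omega',-\delta,-H)$, where $\Omega'=\X\setminus\overline\Omega$.

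\section{Normal coordinates around a minimizing boundary}\label{sec:normal}
\subsection{Laplacian comparison}
\begin{lemma}\label{lem:comp}
Let $\Omega$ be a minimizer in $U$ and let $H$ be any Lipschitz function. Put
\[
b_H(y)=-K\delta(y)-\min\{H(x):x\text{ is a foot of }y\}.
\]
Suppose that $\bD\delta\le b_H\mm$ fails in $\Omega\cap U$. Then there are $\kappa>0$, a bounded $1$-Lipschitz function $\psi$ and a nonempty compact set $Z\subset\Sigma$ with the following properties.
\begin{itemize}
\item[i)] $\psi\le\delta$ near $Z$, while $\psi=0$ and $\liminf_{t\to0}P_t\psi/t\ge\kappa-H$ on $Z$.
\item[ii)] For every neighborhood $W$ of $Z$ and every small $v>0$, there is $F\supset\Omega$ with $F\setminus\Omega\Subset W$, $\mm(F\setminus\Omega)=v$ and $\Per(F)-\Per(\Omega)\le\int_{F\setminus\Omega}(H-\kappa)\dd\mm$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: a function touching $\delta$ from below.} Since $b_H$ is upper semicontinuous, there are an open set $O\Subset\Omega\cap U$, a bounded Lipschitz function $b$ with $b\ge b_H$ on $O$, and $0\le\xi\in\Lip_c(O)$, such that $-\int\la\nabla\delta,\nabla\xi\ra\dd\mm>\int b\xi\dd\mm$. Let $\zeta$ be a good cut-off supported in $\Omega$ and equal to $1$ on $O$, and let $f=\zeta\delta$. Then $\bD f\le C_0\mm$ for some $C_0\ge0$, so $P_tf\le f+C_0t$. We increase $b$ outside $\supp\xi$ so that $b\ge C_0+1$ on $\X\setminus O$. Define
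\[
\varphi=\int_0^\infty e^{-\lambda s}P_s(\lambda f-b)\dd s .
\]
As $\lambda\to\infty$, $\lambda\int(\varphi-f)\xi\dd\mm$ tends to $-\int(\la\nabla f,\nabla\xi\ra+b\xi)\dd\mm>0$. Fix $\lambda$ such that $M=\sup(\varphi-f)>0$. The function $\varphi$ is bounded and continuous, is negative outside a compact set, and satisfies
\begin{equation}\label{eq:res}
P_t\varphi=\varphi+t\big(\lambda(\varphi-f)+b\big)+o(t)\qquad\text{uniformly on }\X.
\end{equation}
So $Y=\{\varphi-f=M\}$ is compact and nonempty. At $y\in Y$, the inequality $P_t(\varphi-f)\le M$ gives $\lambda M+b(y)\le C_0$. Hence $Y\subset O$.

\emph{Step 2: transport to the boundary.} Let $\psi(x)=\max_y\{\varphi(y)-M-\sfd(x,y)\}$. This function is bounded and $1$-Lipschitz, and $\psi\ge\varphi-M$. If $x\notin\Omega$, the quantity to be maximized is the sum of the nonpositive terms $\varphi(y)-f(y)-M$ and $f(y)-\sfd(x,y)$. Therefore $\psi\le0$ outside $\Omega$. For small $s>0$ the sets $\{\psi\ge-s\}\setminus\Omega$ are compact, and as $s\to0$ they decrease to the set $Z$ of feet of points of $Y$. If $x\in Z$, every maximizer $y$ belongs to $Y$ and has $x$ as a foot, so that
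\[
\lambda(\varphi-f)(y)+b(y)+K\sfd(x,y)+H(x)\ge\lambda M=:2\kappa .
\]
By compactness, for $x$ in a small open neighborhood $W\Subset U$ of $Z$, every maximizer $y$ lies in $O\setminus\{x\}$ and satisfies this inequality with $\kappa$ in place of $2\kappa$. For such $x,y$ we have $\psi(x)\le\delta(y)-\sfd(x,y)\le\delta(x)$. Also $\psi$ grows at unit rate along a geodesic from $x$ to $y$, so $|\nabla\psi|=1$ a.e.\ in $W$. Finally, by \eqref{eq:res},
\[
P_t\psi(x)\ge P_t\psi(y)-e^{-Kt}\sfd(x,y)\ge P_t\varphi(y)-M-e^{-Kt}\sfd(x,y)\ge\psi(x)+t(\kappa-H(x))-o(t),
\]
uniformly in $W$. This proves i), and shows that $\bD\psi\ge(\kappa-H)\mm$ in $W$.

\emph{Step 3: competitors.} For small $s>0$, let $F_s=\Omega\cup\{\psi>-s\}$. Choose a Lipschitz $\theta$ with values in $[0,1]$ and compact support in $W$, equal to $\min\{(\psi+s)^+/\epsilon,1\}$ on $\X\setminus\Omega$. Then $|\nabla\theta|=\la\nabla\theta,\nabla\psi\ra$ a.e.\ outside $\Omega$. Take locally Lipschitz $\chi_n\colon W\to[0,1]$ with $\chi_n\to\chi_{\X\setminus\Omega}$ in $L^1(W)$ and $\int_W|\nabla\chi_n|\dd\mm\to\sigma(W)$. The measures $|\nabla\chi_n|\mm$ then converge narrowly to $\sigma$ in $W$. Test the bound on $\bD\psi$ with $\chi_n\theta$ and let $n\to\infty$:
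\[
\int_{\X\setminus\Omega}|\nabla\theta|\dd\mm\le\int\theta\dd\sigma+\int_{\X\setminus\Omega}\theta(H-\kappa)\dd\mm .
\]
Using the approximations $(1-\theta)\chi_n$, we see that the total variation of $(1-\theta)\chi_{\X\setminus\Omega}$ in $W$ is at most
\[
\int_W(1-\theta)\dd\sigma+\int_{\X\setminus\Omega}|\nabla\theta|\dd\mm\le\sigma(W)+\int_{\X\setminus\Omega}\theta(H-\kappa)\dd\mm .
\]
Letting $\epsilon\to0$ gives the perimeter bound in ii) for $F_s$. The function $s\mapsto\mm(F_s\setminus\Omega)$ is positive by \eqref{eq:density}, is continuous because $|\nabla\psi|=1$ a.e.\ in $W$, and tends to $\mm(Z)=0$ as $s\to0$. So it takes all small positive values.
\end{proof}

\begin{proposition}\label{prop:lap}
Let $\Omega$ be a minimizer in $U$. With the prescribed $H$ in case {\rm(P)}, and with some constant $H$ in case {\rm(I)},
\begin{equation}\label{eq:lap}
\bD\delta\le-(H\circ\pi+K\delta)\mm\ \text{ in }\Omega\cap U,\qquad \bD\delta\ge-(H\circ\pi+K\delta)\mm\ \text{ in }\Omega'\cap U .
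\end{equation}
\end{proposition}

\begin{proof}
In case (P), property ii) for $\Omega$ or $\Omega'$ would contradict minimality.

In case (I), suppose that both bounds fail for the same constant $H$. The lemma gives $\psi,Z$ for $(\Omega,H)$ and $\psi',Z'$ for $(\Omega',-H)$. Near a point $x\in Z\cap Z'$ we would have $\psi+\psi'\le0$, hence $P_t(\psi+\psi')(x)\le o(t)$ by \eqref{eq:gauss}, contrary to i). So $Z\cap Z'=\emptyset$. By ii) we can add a volume $v$ to $\Omega$ near $Z$ and remove the same volume near $Z'$, strictly decreasing the perimeter. This is impossible. Thus the sets of constants for which the first, respectively the second, bound holds cover $\R$. They are closed and neither is all of $\R$, so they intersect.
\end{proof}

From now on $\Omega$ is a minimizer and $H$ is as in Proposition \ref{prop:lap}.

\subsection{The perimeter as quotient measure}
Put $J^0_x(s)=\exp(-H(x)s-Ks^2/2)$.

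\begin{proposition}[Normal coordinates]\label{prop:nc}
For $\sigma$-a.e.\ $x$ there is exactly one ray $\gamma_x\colon I_x\to\X$ with $\gamma_x(0)=x$, and $0$ is interior to $I_x$. We have
\begin{equation}\label{eq:nc}
\mm=\int_\Sigma(\gamma_x)_\#(J_x\dd s)\dd\sigma(x)
\end{equation}
on $U$, and on $\X$ if $\partial\Omega\subset U$. The density $J_x$ satisfies \eqref{eq:CD} and $J_x(0)=1$. Extend $J_x$ by zero outside $I_x$. Then the \emph{deficit}
\[
D_x(s):=1-J_x(s)/J^0_x(s)\in[0,1]
\]
is nondecreasing for $s\ge0$ and nonincreasing for $s\le0$.
\end{proposition}

\begin{proof}
Consider the rays with $x=\gamma_\alpha(0)\in\Sigma$. By \eqref{eq:CD}, $\log(h_\alpha/J^0_x)$ is concave. By \eqref{eq:lap}, for $\sfq$-a.e.\ such $\alpha$, its derivative is nonpositive for small $s>0$ and nonnegative for small $s<0$. So $h_\alpha/J^0_x$ is monotone on either side of $0$, with maximum $h_\alpha(0)>0$. Let $Q^+$ and $Q^-$ be the sets of these rays that meet $\Omega$ and $\Omega'$, respectively. Let $\sigma^\pm$ be the image of $h_\alpha(0)\,\sfq|_{Q^\pm}$ under $\alpha\mapsto\gamma_\alpha(0)$. We claim that $\sigma^+=\sigma^-=\sigma$.

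Let $0\le\xi\in C_c(U)$. Let $\zeta$ be a good cut-off supported in $U$ and equal to $1$ near $\supp\xi$, and put $v_t=P_t(\zeta\chi_\Omega)$. The gradient estimate gives
\[
\limsup_{t\to0}\int\xi|\nabla v_t|\dd\mm\le\int\xi\dd\sigma .
\]
By \eqref{eq:gauss} and \eqref{eq:density}, $c\le v_t\le1-c$ on $\Sigma\cap\supp\xi$ for small $t$. Moreover $v_t\to\zeta\chi_\Omega$ pointwise off $\partial\Omega$. Thus, for fixed $\alpha\in Q^+$ and $x=\gamma_\alpha(0)$,
\[
\int_{I_\alpha\cap(0,\infty)}\xi(\gamma_\alpha)\,|(v_t\circ\gamma_\alpha)'|\,h_\alpha\dd s\ge\xi(x)h_\alpha(0)(1-v_t(x))-o(1).
\]
The same holds on the negative side for $\alpha\in Q^-$, with $v_t(x)$ in place of $1-v_t(x)$. Fatou's lemma shows that $\sigma^\pm$ are locally finite in $U$. The error above can be taken at most $\xi(x)h_\alpha(0)$, so dominated convergence gives
\begin{equation}\label{eq:mix}
\limsup_{t\to0}\Big(\int\xi(1-v_t)\dd\sigma^++\int\xi v_t\dd\sigma^-\Big)\le\int\xi\dd\sigma .
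\end{equation}
On the other hand, lower semicontinuity of the total variation along $\min\{(\pm\delta)^+/r,1\}$ gives
\[
\int\xi\dd\sigma\le\lim_{r\to0}\frac1r\int_{\{0<\pm\delta<r\}}\xi\dd\mm=\int\xi\dd\sigma^\pm .
\]
So $\sigma^\pm\ge\sigma$, and \eqref{eq:mix} yields $c\int\xi\dd(\sigma^+-\sigma)+c\int\xi\dd(\sigma^--\sigma)\le0$. This proves the claim.

Consequently $\sigma$-a.e.\ $x$ is a foot both of a point of $\Omega$ and of a point of $\Omega'$. The two segments form a geodesic, because $\delta$ is $1$-Lipschitz. By non-branching, only one ray contains $x$, and $x$ is interior to it. Since $h_\alpha(0)>0$, this accounts for $\sfq$-a.e.\ ray in $Q^+\cup Q^-$. We may therefore index the rays by $x$ and put $J_x=h_\alpha/h_\alpha(0)$.
\end{proof}

In particular $\delta_\#(\mm|_A)\le C\dd s$ for every compact $A\subset U$. We extend $\gamma_x$ by constants beyond the endpoints of $I_x$.

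\section{Normal variations}\label{sec:var}
\begin{lemma}\label{lem:graph}
Let $\psi\in\Lip_c(U)$ with $L=\Lip\psi\le1/2$, and let $\Omega_\psi=\{\delta>\psi\}$. Let $s_x$ be the unique solution of $s=\psi(\gamma_x(s))$. Then
\begin{align}
\Per(\Omega_\psi)-\Per(\Omega)&\le\int_\Sigma\Big[J_x(s_x)\Big(1+\frac{(\lip_a\psi)^2(\gamma_x(s_x))}{2(1-L)^2}\Big)-1\Big]\dd\sigma(x),\label{eq:graph}\\
\int(\chi_\Omega-\chi_{\Omega_\psi})g\dd\mm&=\int_\Sigma\int_0^{s_x}g(\gamma_x(s))J_x(s)\dd s\dd\sigma(x)\qquad\text{for continuous }g.\label{eq:vol}
\end{align}
\end{lemma}

\begin{proof}
The function $q_x(s)=s-\psi(\gamma_x(s))$ satisfies $q_x'\ge1-L$. So $s_x$ is well defined, and \eqref{eq:vol} follows from \eqref{eq:nc}. Put $G=1+(\lip_a\psi)^2/(2(1-L)^2)$. Almost everywhere along the rays,
\[
|\nabla(\delta-\psi)|\le\big((q_x')^2+|\nabla\psi|^2\big)^{1/2}\le G\,q_x' .
\]
Take $0\le\xi\in C_c(U)$ equal to $1$ near $\supp\psi$. Lower semicontinuity along $\min\{(\delta-\psi)^+/\epsilon,1\}$ gives
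\[
\int\xi\dd\Per(\Omega_\psi,\cdot)\le\limsup_{\epsilon\to0}\int_\Sigma\frac1\epsilon\int_{\{0<q_x<\epsilon\}}(\xi G)(\gamma_x)J_xq_x'\dd s\dd\sigma\le\int_\Sigma(\xi G)(\gamma_x(s_x))J_x(s_x)\dd\sigma .
\]
The last step is the reverse Fatou lemma: $G$ and $J_x$ are upper semicontinuous, and the inner averages are bounded and vanish for $x$ outside a compact set. If $\psi(x)=0$ then $s_x=0$. Otherwise both $x$ and $\gamma_x(s_x)$ lie in $\supp\psi$. In either case $\xi(\gamma_x(s_x))=\xi(x)$. Subtracting $\int\xi\dd\sigma$, we obtain \eqref{eq:graph}.
\end{proof}

\begin{proposition}[The deficit estimate]\label{prop:key}
For every $\phi$ as in Theorem \ref{thm:main}(3),
\begin{equation}\label{eq:key}
\limsup_{r\to0}\frac2{r^2}\int_\Sigma D_x(r\phi(x))\dd\sigma(x)\le\int_\Sigma\big((\lip_a\phi)^2+(\partial_\nu H-K)\phi^2\big)\dd\sigma .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\phi\ne0$. A Lipschitz function on a subset of a metric space has a Lipschitz extension with the same $\lip_a$ at the points of the subset \cite{DGP}. After multiplying by a cut-off, we may thus take $\phi\in\Lip_c(U)$.

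We apply Lemma \ref{lem:graph} to $\psi=r(\phi+\tau|\phi|)$. In case (P) we take $\tau=0$. In case (I), the quantity $(\mm(\Omega)-\mm(\Omega_\psi))/r$ is continuous in $\tau$, and by \eqref{eq:vol} it tends to $\tau\int|\phi|\dd\sigma$ as $r\to0$. So we can choose $\tau=\tau(r)\to0$ with $\mm(\Omega_\psi)=\mm(\Omega)$. In both cases $s_x=r\phi(x)(1+o(1))$ uniformly in $x$. Minimality and the upper semicontinuity of $\lip_a\phi$ give
\[
0\le\int_\Sigma\Big[J_x(s_x)-1+\int_0^{s_x}H(\gamma_x)J_x\dd s\Big]\dd\sigma+\frac{r^2}2\int_\Sigma(\lip_a\phi)^2\dd\sigma+o(r^2).
\]
We insert $J_x=J_x^0(1-D_x)$, and use $(J^0_x)'=-(H(x)+Ks)J^0_x$ and the monotonicity of $D_x$. The square bracket is then at most
\[
\int_0^{s_x}\big(H(\gamma_x(s))-H(x)-Ks\big)\dd s+C|s_x|^3-(1-Cr)D_x(s_x).
\]
The reverse Fatou lemma gives \eqref{eq:key} with $D_x(s_x)$ in place of $D_x(r\phi(x))$. For any $\theta\in(0,1)$ and small $r$ we have $D_x(s_x)\ge D_x(\theta r\phi(x))$. Letting $\theta\to1$ concludes the proof.
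\end{proof}

Each point of $\Sigma$ has a neighborhood on which some admissible $\phi$ equals $1$. In case (I), this is where we use that $\Sigma$ is not a single point. Applying \eqref{eq:key} to $\pm\phi$, we get for every compact $A\subset\Sigma$
\begin{equation}\label{eq:D2}
\int_AD_x(s)\dd\sigma(x)\le Cs^2\qquad\text{for all }s\in\R .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:H}]
Since $D_x=1$ outside $I_x$, \eqref{eq:D2} gives \eqref{eq:reach}. The one-sided derivatives of $D_x$ at $0$ exist, by concavity of $\log(1-D_x)$. They vanish for $\sigma$-a.e.\ $x$, by \eqref{eq:D2} and Fatou's lemma. Hence $J_x'(0)=-H(x)$, which also determines the constant in case (I). The other claims are in Proposition \ref{prop:nc}.
\end{proof}

It follows that $(\log J_x)'(s)\to-H(x)$ as $s\to0$. Integrating \eqref{eq:CD} twice, we obtain
\begin{equation}\label{eq:dim}
\liminf_{s\to0}\frac{2D_x(s)}{s^2}\ge\frac{H(x)^2}{N-1}\qquad\text{for $\sigma$-a.e.\ }x .
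\end{equation}

\begin{corollary}\label{cor:lap}
On $U$, and on $\X$ if $\partial\Omega\subset U$,
\begin{equation}\label{eq:dec}
-\bD\delta=a\,\mm+\mu,\qquad a=H\circ\pi+K\delta,\qquad\mu=\int_\Sigma(\gamma_x)_\#(J^0_x\,{\rm d}D_x)\dd\sigma(x).
\end{equation}
Moreover $\mu\ge0$ in $\Omega$. On compact sets, $|a-H|\le C|\delta|$ and $|\mu|(\{|\delta|\le r\})\le Cr^2$ for all $r>0$.
\end{corollary}

\begin{proof}
Integrate by parts along the rays, using ${\rm d}J_x=-(H(x)+Ks)J_x\dd s-J_x^0\,{\rm d}D_x$ on $\R$. The bounds follow from the Lipschitz continuity of $H$ and from \eqref{eq:D2}.
\end{proof}

\section{The second fundamental form}\label{sec:II}
\subsection{Smoothing the distance}
Fix a compact set $A\subset U$, and a good cut-off $\zeta$ supported in $U$ and equal to $1$ near a compact neighborhood $A'$ of $A$. We use the notation
\[
A_r=A\cap\{|\delta|<r\},\qquad R_t=\frac1t\int_0^tP_s\dd s,\qquad f=\zeta\delta,\qquad f_t=R_tf,
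\]
\[
e_t=-\Delta f_t=\frac{f-P_tf}t,\qquad B_t=\frac1t\int_0^te^{-2Ks}P_s\big(|\Hess P_{t-s}f|^2\big)\dd s .
\]
For $t\le1$, $f_t$ is a test function with $|\nabla f_t|\le C$, and $e_t$ is Lipschitz with $|e_t|\le C/\sqrt t$. Put $k=\zeta(a-H)$, so that $|k|\le C|\delta|$. The measure $-\bD f$ is the sum of $(\zeta H+k)\mm+\zeta\mu$ and a term with bounded density that vanishes near $A'$. Since $e_t=R_t(-\bD f)$, \eqref{eq:gauss} gives
\begin{equation}\label{eq:et}
e_t=H+R_tk+R_t(\zeta\mu)+O(\sqrt t)\qquad\text{a.e.\ on }A'.
\end{equation}
On $A'$ we also have $\nabla P_tf=\nabla\delta-t\nabla e_t$ and $P_t|\nabla f|^2\le1+Ct^2$. Thus \eqref{eq:bochner} becomes
\begin{equation}\label{eq:riccati}
B_t+\frac t2|\nabla e_t|^2\le\la\nabla e_t,\nabla\delta\ra-K+Ct\qquad\text{a.e.\ on }A'.
\end{equation}
This inequality plays the role of the Riccati equation.

\begin{lemma}\label{lem:smooth}
For small $r$ and $0<t\le r^2$,
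\begin{gather}
\int_{A_r}\big(|e_t-H|+|e_t-a|\big)\dd\mm\le Cr^2,\label{eq:s1}\\
\int_{A_r}\Big(e_t^2+B_t+|\Hess f_t|^2+\frac1t\int_0^t|\Hess P_sf|^2\dd s\Big)\dd\mm\le C\frac{r^2}{\sqrt t},\label{eq:s2}\\
\int_{A_r}\big(|\nabla f_t-\nabla\delta|^2+\big|1-|\nabla f_t|^2\big|\big)\dd\mm\le Cr^2\sqrt t .\label{eq:s3}
\end{gather}
\end{lemma}

\begin{proof}
The measure $|k|\mm+\zeta|\mu|$ gives mass at most $C\rho^2$ to $\{|\delta|\le\rho\}$, for all $\rho$. By \eqref{eq:gauss}, $R_t\chi_{\{|\delta|<r\}}\le Ce^{-|\delta|/r}$. So \eqref{eq:et} and the symmetry of $R_t$ give \eqref{eq:s1}, even with $A'$ in place of $A$. The bound on $e_t^2$ follows, since $|e_t|\le C/\sqrt t$.

Let $\xi$ be a cut-off equal to $1$ on the $r$-neighborhood of $A_r$, supported in $A'\cap\{|\delta|<3r\}$, with $\Lip\xi\le C/r$. By \eqref{eq:dec} and \eqref{eq:s1},
\[
\int\xi\la\nabla(e_t-H),\nabla\delta\ra\dd\mm=\int\xi(e_t-H)\dd(a\mm+\mu)-\int(e_t-H)\la\nabla\xi,\nabla\delta\ra\dd\mm\le C\frac{r^2}{\sqrt t}.
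\]
We have $\int\xi\dd\mm\le Cr$, and $\la\nabla e_t,\nabla\delta\ra\ge-C$ by \eqref{eq:riccati}. Using \eqref{eq:riccati} again,
\begin{equation}\label{eq:s4}
\int\xi\big(B_t+t|\nabla e_t|^2+|\la\nabla e_t,\nabla\delta\ra|\big)\dd\mm\le C\frac{r^2}{\sqrt t}.
\end{equation}
For $s\le t$ we have $P_s\xi\ge c$ on $A_r$. Together with $\Hess f_t=\frac1t\int_0^t\Hess P_sf\dd s$, this proves \eqref{eq:s2}. Finally, on $A$,
\[
\nabla f_t-\nabla\delta=-\frac1t\int_0^ts\nabla e_s\dd s,\qquad|\nabla f_t|^2-1=|\nabla f_t-\nabla\delta|^2-\frac2t\int_0^ts\la\nabla e_s,\nabla\delta\ra\dd s .
\]
So \eqref{eq:s3} follows from \eqref{eq:s4} at the times $s\le t$.
\end{proof}

\subsection{Tangent vector fields}
\begin{lemma}\label{lem:trace}
Let $w\in W^{1,2}\cap L^\infty$ have compact support in $U$, and let $\eta$ be a bounded Borel function supported in $[0,1]$. Then
\[
\lim_{r\to0}\frac1r\int\eta(\delta/r)\,w\dd\mm=\int_0^1\eta\dd s\int_\Sigma w\dd\sigma .
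\]
If $w=0$ $\sigma$-a.e., then $\int_{\{|\delta|<r\}}w^2\dd\mm=o(r^2)$.
\end{lemma}

\begin{proof}
Take Lipschitz $w_n$ with $\sum_n\|w_n-w\|_{W^{1,2}}<\infty$. They converge to $w$ quasi-everywhere, hence $\sigma$-a.e. By \eqref{eq:nc} they also converge in $W^{1,2}$ near $s=0$ along almost every ray. So, for $\sigma$-a.e.\ $x$, the function $w\circ\gamma_x$ has a locally absolutely continuous representative. Its value at $0$ is $w(x)$, and its derivative is bounded by $|\nabla w|\circ\gamma_x$. The first claim follows by dominated convergence.

If $w(x)=0$, we use that $J_x(s)\le CJ_x(s')$ for $s'$ between $0$ and $s$. For $|s|<r$, Cauchy--Schwarz gives $w(\gamma_x(s))^2J_x(s)\le Cr\int_{-r}^r|\nabla w|^2(\gamma_x)J_x\dd s'$. Hence $\int_{\{|\delta|<r\}}w^2\dd\mm\le Cr^2\int_{\{0<|\delta|<r\}}|\nabla w|^2\dd\mm=o(r^2)$.
\end{proof}

\begin{proposition}[Sobolev extension of the normal]\label{prop:normal}
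For every compact $A_0\subset U$ there is $\nn\in\V$ with
\begin{equation}\label{eq:n}
\int_{A_0\cap\{|\delta|<r\}}|\nn-\nabla\delta|^2\dd\mm\le Cr^3 .
\end{equation}
Its trace is $\nu$ in the interior of $A_0$. The traces of tangent fields are dense in $\nu^\perp$, and every tangent field $V$ satisfies
\begin{equation}\label{eq:tan}
\int_{\{|\delta|<r\}}\la V,\nabla\delta\ra^2\dd\mm=o(r^2).
\end{equation}
\end{proposition}

\begin{proof}
Take $\xi\in\Lip_c(U)$ equal to $1$ on $A_0$, and let $A=\supp\xi$. Put $r_n=2^{-n}$, $V_n=\xi\nabla f_{r_n^2}$ and $\theta_n=\min\{(2-|\delta|/r_{n+1})^+,1\}$. For a large $n_0$ define
\[
\nn=V_{n_0}+\sum_{n\ge n_0}\theta_n(V_{n+1}-V_n).
\]
By \eqref{eq:s2} and \eqref{eq:s3}, the squared $H^{1,2}_H$ norm of the $n$-th term is at most $C(r_n+r_n^{-2}r_n^3)$. So the series converges in $H^{1,2}_H$. On $\{r_{n+1}\le|\delta|\le r_n\}$ we have $\nn=(1-\theta_n)V_n+\theta_nV_{n+1}$. Hence $\nn$ is bounded, and \eqref{eq:n} follows from \eqref{eq:s3}.

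For $V\in\V$ supported in the interior of $A_0$, Lemma \ref{lem:trace} and \eqref{eq:n} give
\[
-\int_\Omega\dive V\dd\mm=\lim_{r\to0}\frac1r\int_{\{0<\delta<r\}}\la V,\nabla\delta\ra\dd\mm=\int_\Sigma\la V,\nn\ra\dd\sigma .
\]
This identifies the trace of $\nn$. The field $V-\la V,\nn\ra\nn$ belongs to $\V$, and its trace is the projection of $V$ on $\nu^\perp$. This proves density. If $V$ is tangent, Lemma \ref{lem:trace} applied to $\la V,\nn\ra$ and \eqref{eq:n} give \eqref{eq:tan}.
\end{proof}

\subsection{Construction of the tensor}
\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
For tangent $V$, let $\mathcal R(V,V)$ be the right side of \eqref{eq:reilly}. Let $\eta\ge0$ be a bounded Borel function supported in $[0,1]$, and put $\bar\eta=\int\eta$ and $\eta_r=\eta(\delta/r)/r$. We apply \eqref{eq:ric} to $\theta=\int_{-\infty}^{\delta/r}\eta$, which converges boundedly and everywhere to $\bar\eta\chi_\Omega$. The term containing $V\dive V$ tends to zero by \eqref{eq:tan}. Hence
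\begin{equation}\label{eq:lim1}
\bar\eta\,\mathcal R(V,V)=\lim_{r\to0}\int\eta_r\la\nabla_VV,\nabla\delta\ra\dd\mm .
\end{equation}

Now let $\eta$ be Lipschitz, let $\supp V\subset A$, and let $t/r^2\in(0,1]$ be fixed. By \eqref{eq:s3}, replacing $\nabla\delta$ by $\nabla f_t$ in \eqref{eq:lim1} causes an error $O(\sqrt r)$. With $w=\la V,\nabla f_t\ra$ we have $\la\nabla_VV,\nabla f_t\ra=\la\nabla w,V\ra-\Hess f_t(V,V)$. Both $w$ and $\la V,\nabla\delta\ra$ have norm $o(r)$ in $L^2(A_r)$, by \eqref{eq:tan} and \eqref{eq:s3}. Therefore
\[
\int\eta_r\la\nabla w,V\ra\dd\mm=-\int w\big(\eta_r\dive V+r^{-2}\eta'(\delta/r)\la V,\nabla\delta\ra\big)\dd\mm\to0 .
\]
Call $T$ a \emph{test tensor} if it is a finite sum $\sum_iV_i\otimes W_i$ of products of tangent fields. Polarize $\mathcal R$ and put $\mathcal R(T)=\sum_i\mathcal R(V_i,W_i)$. For fields supported in $A$, we have shown that
\begin{equation}\label{eq:lim2}
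\bar\eta\,\mathcal R(T)=-\lim_{r\to0}\int\eta_r\,\Hess f_t:T\dd\mm .
\end{equation}
By Cauchy--Schwarz, \eqref{eq:s2}, and Lemma \ref{lem:trace} applied to $|T|^2$, we get $|\mathcal R(T)|\le C\|T\|_{L^2(\sigma)}$, with $C$ depending on $A$ but not on $T$.

By Proposition \ref{prop:normal}, the test tensors supported in an open set $U_0\Subset U$ are dense among the square integrable $2$-tensors on $\nu^\perp$ over $\Sigma\cap U_0$. The Riesz theorem gives a unique $\II^+\in L^2_{loc}(\sigma)$ with $\mathcal R(T)=\int\II^+:T\dd\sigma$, and it is symmetric. This is \eqref{eq:reilly}, and \eqref{eq:lim1} with $\eta=\chi_{(0,1)}$ is \eqref{eq:defII}. We define $\II^-$ as minus the tensor obtained from $\Omega'$. Adding \eqref{eq:reilly} for $\Omega$ and for $\Omega'$ gives
\[
\int_\Sigma(\II^+-\II^-)(V,V)\dd\sigma=\bRic(V,V)(\Sigma)\ge0 .
\]
Since $V$ can be multiplied by any Lipschitz function, $\II^+\ge\II^-$.
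\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\omega\in\Lip_c(U)$, let $A$ be a compact neighborhood of its support, and take $\nn$ as in Proposition \ref{prop:normal} with $A_0=A$. Let ${\sf g}$ and ${\sf g}_\Sigma$ be the metric tensors of $\X$ and of $\nu^\perp$, and put $S=\omega({\sf g}-\nn\otimes\nn)$. For a test tensor $T$, the function $|T-S|^2$ is a polynomial in $\omega$ and in scalar products of fields of $\V$, because $|{\sf g}|^2=N$. Its trace on $\Sigma$ is $|T-\omega{\sf g}_\Sigma|^2$, because the module over $\Sigma$ also has dimension $N$. We approximate $\omega{\sf g}_\Sigma$ by test tensors in \eqref{eq:lim2}, with $t=r^2$. By \eqref{eq:s2}, Lemma \ref{lem:trace} and $\tr\Hess f_t=-e_t$,
\[
\bar\eta\int\omega\tr\II^+\dd\sigma=-\lim_{r\to0}\int\eta_r\Hess f_t:S\dd\mm=\lim_{r\to0}\int\eta_r\omega\big(e_t+\Hess f_t(\nn,\nn)\big)\dd\mm .
\]
The first term tends to $\bar\eta\int\omega H\dd\sigma$ by \eqref{eq:s1}. In the second we may replace $\nn$ by $\nabla f_t$, with an error $O(r)$, by \eqref{eq:s2}, \eqref{eq:s3} and \eqref{eq:n}. It then becomes
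\[
\frac12\int(1-|\nabla f_t|^2)\dive(\eta_r\omega\nabla f_t)\dd\mm .
\]
The divergence is bounded by $Cr^{-2}$, so this is $O(r)$ by \eqref{eq:s3}. Thus $\tr\II^+=H$, and by symmetry $\tr\II^-=H$. Since $\II^+\ge\II^-$, the two tensors coincide.
\end{proof}

\begin{example}\label{ex:two}
On $\R\times\mathbb S^1$ consider the metric ${\rm d}s^2+e^{-2|s|}{\rm d}\theta^2$ and the measure ${\rm d}s\,{\rm d}\theta$. Replacing $|s|$ by $\sqrt{s^2+\epsilon^2}$ gives weighted manifolds with ${\rm Ric}_3\ge-2$, so the space is $\RCD(-2,3)$. The set $\{s>0\}$ is a perimeter minimizer, since it is calibrated by $\partial_s$. Here $\II^\pm=\pm{\sf g}_\Sigma$.
\end{example}

\section{The stability inequality}\label{sec:stab}
In view of Proposition \ref{prop:key}, it remains to bound the deficit from below with the sharp constant.

\begin{proposition}\label{prop:lower}
For every $0\le\xi\in C_c(\Sigma)$,
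\begin{equation}\label{eq:lower}
\liminf_{r\to0^+}\frac2{r^2}\int_\Sigma\xi(x)D_x(\pm r)\dd\sigma(x)\ge\int_\Sigma\xi\,\Lambda^\pm\dd\sigma .
\end{equation}
\end{proposition}

\begin{proof}
By symmetry we treat the plus sign. The measures $2r^{-2}D_x(r)\,\sigma$ are locally bounded by \eqref{eq:D2}. It suffices to show that each weak limit point dominates both $\frac{H^2}{N-1}\sigma$ and $|\II^+|^2\sigma$. The first bound follows from \eqref{eq:dim} and Fatou's lemma. For the second, we fix $\omega\in\Lip_c(U)$ and prove that
\begin{equation}\label{eq:goal}
\int\omega^2|\II^+|^2\dd\sigma\le\ell:=\liminf_{r\to0}\frac2{r^2}\int\omega^2D_x(r)\dd\sigma .
\end{equation}
Let $A\subset U$ be a compact neighborhood of $\supp\omega$. Given $\epsilon\in(0,1/4)$, put
\[
t=\epsilon^4r^2,\qquad\eta(s)=\big(\min\{s/\epsilon,1-s\}\big)^+,\qquad G_r=\{x\in\Sigma:D_x(r)\le\sqrt r\},
\]
\[
L_r=A\cap\{0<\delta<r\},\qquad \tilde L_r=L_r\cap\pi^{-1}(G_r),\qquad w=\omega^2\eta(\delta/r),\qquad \tilde w=w\chi_{\tilde L_r}.
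\]
The symbol $o(\cdot)$ refers to $r\to0$ with $\epsilon$ fixed. By \eqref{eq:D2}, $\mm(L_r\setminus\tilde L_r)\le Cr^{5/2}$. For $x\in G_r$ we have $[0,r]\subset I_x$, and $J_x=1+O(\sqrt r)$ on $[0,r]$.

\emph{Step 1: integration along the rays from $G_r$.} The derivative of $a$ along a ray is $K$. We multiply \eqref{eq:riccati} by $\eta(s/r)$ and integrate by parts with respect to ${\rm d}s$. Along $\gamma_x$, for a.e.\ $x\in G_r\cap\supp\omega$,
\[
\int_0^r\eta(s/r)B_t\dd s\le\frac1r\int_0^r(e_t-a)\dd s+\frac2{\epsilon r}\int_0^{\epsilon r}|e_t-a|\dd s+Cr^3 .
\]
We integrate against $\omega^2\sigma$ on $G_r$, and use $\omega(x)^2=\omega(\gamma_x(s))^2J_x(s)+O(\sqrt r)$. By \eqref{eq:s2}, and by \eqref{eq:s1} with the radii $r$ and $\epsilon r$,
\begin{equation}\label{eq:step1}
\int\tilde wB_t\dd\mm\le\frac1r\int_{\tilde L_r}\omega^2(e_t-a)\dd\mm+C\epsilon r+o(r).
\end{equation}

\emph{Step 2: comparison with the deficit.} By \eqref{eq:et}, on $L_r$ we have
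\[
e_t-a\le R_t(\zeta|\mu|)+(R_tk-k)+C\sqrt t,\qquad|R_tk-k|\le Cr .
\]
Put $\vartheta=\omega^2\chi_{L_r}$. Since $R_t(\zeta|\mu|)\ge0$ and $R_t$ is symmetric,
\begin{equation}\label{eq:step2}
\int_{\tilde L_r}\omega^2(e_t-a)\dd\mm\le\int R_t\vartheta\;\zeta\dd|\mu|+\int(R_t\vartheta-\vartheta)k\dd\mm+C\epsilon r^2+o(r^2).
\end{equation}
By \eqref{eq:gauss},
\[
|R_t\vartheta-\vartheta|\le C\sqrt t\,\chi_{\{0<\delta<r\}}+Ce^{-|\delta|/\sqrt t}+Ce^{-|\delta-r|/\sqrt t}.
\]
Since $|k|\le C|\delta|$, the second integral on the right of \eqref{eq:step2} is at most $Cr\sqrt t\le C\epsilon r^2$. For the first one, put $r'=(1+\sqrt\epsilon)r$ and distinguish three regions.
\begin{itemize}
\item The region $\{|\delta|\le\sqrt\epsilon\,r\}$ has $\zeta|\mu|$-measure at most $C\epsilon r^2$.
\item On $\{\sqrt\epsilon\,r<\delta<r'\}$ we have $R_t\vartheta\le\omega^2+C\sqrt t$. By \eqref{eq:dec}, this region contributes at most $\int\omega^2D_x(r')\dd\sigma+Cr^3$.
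\item Elsewhere $\delta$ is at distance at least $\sqrt\epsilon\,r$ from $[0,r]$, so $R_t\vartheta\le C\epsilon e^{-|\delta|/r}$. The contribution is at most $C\epsilon r^2$.
\end{itemize}
Together with \eqref{eq:step1}, this gives
\begin{equation}\label{eq:step2b}
\liminf_{r\to0}\frac1r\int\tilde wB_t\dd\mm\le(1+\sqrt\epsilon)^2\,\frac\ell2+C\epsilon .
\end{equation}

\emph{Step 3: duality.} Let $T$ be a test tensor. By \eqref{eq:lim2}, applied to $\omega^2T$,
\begin{equation}\label{eq:step3}
\bar\eta\int\omega^2\,\II^+:T\dd\sigma=-\lim_{r\to0}\frac1{rt}\int_0^t\int_{L_r}w\,\Hess P_{t-s}f:T\dd\mm\dd s .
\end{equation}
We have $\|\nabla w\|_2^2\le C/(\epsilon r)$. So, for $s\le t$,
\begin{equation}\label{eq:step3b}
\|w-P_s\tilde w\|_2\le\sqrt t\,\|\nabla w\|_2+\|w-\tilde w\|_2\le\big(C\epsilon^{3/2}+o(1)\big)\sqrt r .
\end{equation}
By \eqref{eq:s2}, $\frac1{rt}\int_0^t\int_{L_r}|\Hess P_{t-s}f|^2\dd\mm\dd s\le C\epsilon^{-2}$. Hence replacing $w$ by $P_s\tilde w$ in \eqref{eq:step3} causes an error of at most $C\sqrt\epsilon+o(1)$. After this replacement we apply Cauchy--Schwarz with the weight $P_s\tilde w\ge0$. By the symmetry of $P_s$, the expression is bounded in absolute value by
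\[
(1+o(1))\Big(\frac1r\int\tilde wB_t\dd\mm\Big)^{1/2}\Big(\frac1r\int_{L_r}R_t\tilde w\,|T|^2\dd\mm\Big)^{1/2}.
\]
By \eqref{eq:step3b} and Lemma \ref{lem:trace}, the quantity in the last parentheses is at most $\bar\eta\int\omega^2|T|^2\dd\sigma+C\epsilon+o(1)$. We let $r\to0$ using \eqref{eq:step2b}, and then let $\epsilon\to0$, so that $\bar\eta\to1/2$. The result is
\[
\Big|\int\omega^2\,\II^+:T\dd\sigma\Big|\le\ell^{1/2}\Big(\int\omega^2|T|^2\dd\sigma\Big)^{1/2}.
\]
Test tensors are dense, so \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Take finitely many functions $0\le\xi_i\in C_c(\Sigma)$ whose sum is at most $1$ and equals $1$ on $\supp\phi$,such that $\phi$ oscillates by at most $\epsilon$ on each $\supp\xi_i$. If $\phi$ has constant sign on $\supp\xi_i$, let $c_i$ be its value of least modulus there. Otherwise let $c_i=0$. By monotonicity, $D_x(r\phi(x))\ge\sum_i\xi_i(x)D_x(rc_i)$. Thus \eqref{eq:lower} gives
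\[
\liminf_{r\to0}\frac2{r^2}\int D_x(r\phi(x))\dd\sigma\ge\sum_i\int\xi_i\big(\Lambda^+(c_i^+)^2+\Lambda^-(c_i^-)^2\big)\dd\sigma .
\]
Letting $\epsilon\to0$ and comparing with \eqref{eq:key}, we obtain \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:app}]
The inequality in (1) is contained in \eqref{eq:stab}. If the compact set $\Sigma$ is disconnected, it carries a nonzero locally constant function with zero mean, and then $K+H^2/(N-1)\le0$.

We turn to (2). Comparing $\Omega$ with $\Omega\cup B_\rho(o)$, for $\rho\in(R,2R)$ chosen by the coarea formula, gives $\sigma(B_R(o))\le CR^2$ for $R\ge1$. Fix $s\in\R$. For large $R$, apply Lemma \ref{lem:graph} to
\[
\psi=s\min\Big\{\Big(2-\frac{\log\sfd(o,\cdot)}{\log R}\Big)^+,1\Big\}.
\]
Here $J_x=1-D_x\le1$, and $s_x=s$ on $B_{R/2}(o)$. Minimality gives
\[
\int_{B_{R/2}(o)}D_x(s)\dd\sigma\le2\int(\lip_a\psi)^2(\gamma_x(s_x))\dd\sigma\le\frac{8s^2}{\log^2R}\int_{\{R/2\le\sfd(o,\cdot)\le2R^2\}}\frac{{\rm d}\sigma}{\sfd(o,\cdot)^2}\le\frac{Cs^2}{\log R}.
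\]
Hence $D_x\equiv0$ for $\sigma$-a.e.\ $x$, and for such $x$ the ray $\gamma_x$ is a line. By the splitting theorem \cite{GigS}, $\X=\R\times{\rm Y}$, and the first coordinate is the common limit, as $s\to\infty$, of $s-\sfd(\cdot,\gamma_x(s))$ and $\sfd(\cdot,\gamma_x(-s))-s$. The $1$-Lipschitz function $\delta$ lies between these two functions. So it equals the first coordinate.
\end{proof}

\section{Heat content asymptotics}\label{sec:heat}
Let $\Omega$ be bounded with $\partial\Omega\subset U$, so that \eqref{eq:nc} and Corollary \ref{cor:lap} apply on all of $\Omega$. In this section, integrals with respect to $\mm$ are over $\Omega$. Let $P_t^\Omega$ be the Dirichlet heat semigroup, which is symmetric and sub-Markovian, and let $u_t=P_t^\Omega\chi_\Omega$. We use the following functions of $\rho\ge0$:
\[
w_t=\erf\frac\rho{2\sqrt t},\qquad g_t=w_t'=\frac{e^{-\rho^2/4t}}{\sqrt{\pi t}},\qquad z_t=\frac\rho2(1-w_t).
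\]
They solve $\partial_tw=w''$ and $\partial_tz=z''+g$. We regard them as functions on $\Omega$ by putting $\rho=\delta$. Then $w_t,z_t\in W^{1,2}_0(\Omega)$.

Write $\mathcal L(v)=\int\la\nabla v,\nabla\delta\ra\dd\mm$. For bounded $v\in W_0^{1,2}(\Omega)$ and Lipschitz $g$, Corollary \ref{cor:lap} gives
\begin{align}
\Big|\mathcal L(vg)-\int vgH\dd\mm\Big|&\le\|v\|_\infty\int|g|\dd(C\delta\,\mm+\mu),\label{eq:L1}\\
\mathcal L(vg)-\int vgH\dd\mm&\ge-C\int|v|g\,\delta\dd\mm-\|v^-\|_\infty\int g\dd\mu\qquad\text{if }g\ge0 .\label{eq:L2}
\end{align}
Indeed, these hold for $v\in\Lip_c(\Omega)$, and extend by approximation and truncation. For $t\le1$ we have $\int g_t\dd\mm\le C$ and $\int g_t\dd(\delta\,\mm+\mu)\le C\sqrt t$.

\begin{lemma}\label{lem:heat}
For $t\le1$ we have $u_t\le w_t+C\sqrt t$ and $\|w_t-u_t-Hz_t\|_{L^1}\le Ct^{5/4}$.
\end{lemma}

\begin{proof}
Let $v_0\in L^\infty(\Omega)$ and $v_s=P_s^\Omega v_0$. Since $|\nabla\delta|=1$, we have $\frac{\rm d}{{\rm d}s}\int v_sw_{t-s}\dd\mm=-\mathcal L(v_sg_{t-s})$. Also $\int v_t\dd\mm=\int v_0u_t\dd\mm$. Therefore
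\begin{equation}\label{eq:dual}
\int v_0(w_t-u_t)\dd\mm=\int_0^t\mathcal L(v_sg_{t-s})\dd s .
\end{equation}
If $v_0\ge0$, the right side is at least $-C\sqrt t\,\|v_0\|_1$ by \eqref{eq:L2}. This proves the first claim.

Now let $|v_0|\le1$. With $z$ and $g$ evaluated at time $t-s$,
\[
\frac{\rm d}{{\rm d}s}\int v_sHz\dd\mm=-\int v_sHg\dd\mm-\mathcal L(v_sHz')+\int v_sz'\la\nabla H,\nabla\delta\ra\dd\mm-\int z\la\nabla v_s,\nabla H\ra\dd\mm .
\]
Since $|z'|\le Ce^{-\delta/\sqrt t}$, the second and third terms are $O(\sqrt t)$, the second by \eqref{eq:L1}. The last is bounded by $C\|z\|_2\|\nabla v_s\|_2\le Ct^{3/4}s^{-1/2}$. Hence
\[
\int v_0Hz_t\dd\mm=\int_0^t\int v_sHg_{t-s}\dd\mm\dd s+O(t^{5/4}).
\]
By \eqref{eq:L1}, the double integral differs from \eqref{eq:dual} by $O(t^{3/2})$. All the bounds are uniform in $v_0$, so the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
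We use the two identities
\begin{equation}\label{eq:1d}
w_t-\int_0^t(w_sg_{t-s})'\dd s=1-2\erfc\frac\rho{\sqrt t},\qquad\int_0^t\int_0^\infty z_sg_{t-s}\dd\rho\dd s=\frac{t^{3/2}}{6\sqrt\pi}.
\end{equation}
To check them, take Laplace transforms in $t$ at the point $\lambda^2$. The transforms of $w$, $g$ and $z$ are $(1-e^{-\lambda\rho})/\lambda^2$, $e^{-\lambda\rho}/\lambda$ and $\rho e^{-\lambda\rho}/(2\lambda^2)$.

Taking $v_0=1$ in \eqref{eq:dual} and using the first identity, we find
\begin{equation}\label{eq:Q}
Q_\Omega(t)=\mm(\Omega)-2\int_0^\infty\erfc\Big(\frac\rho{\sqrt t}\Big)\int_\Sigma J_x(\rho)\dd\sigma\dd\rho+\int_0^t\mathcal L\big((w_s-u_s)g_{t-s}\big)\dd s .
\end{equation}
Put $j(\rho)=2\rho^{-2}\int D_x(\rho)\dd\sigma$. This function is bounded by \eqref{eq:D2}, and $\liminf_{\rho\to0}j(\rho)\ge\int\Lambda^+\dd\sigma$ by Proposition \ref{prop:lower}. For all $\rho>0$,
\[
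\int_\Sigma J_x(\rho)\dd\sigma=\Per(\Omega)-\rho\int H\dd\sigma+\frac{\rho^2}2\Big(\int(H^2-K)\dd\sigma-j(\rho)\Big)+O(\rho^3).
\]
The integrals of $\erfc y$, $y\erfc y$ and $y^2\erfc y$ over $(0,\infty)$ are $1/\sqrt\pi$, $1/4$ and $1/(3\sqrt\pi)$. So the second term on the right of \eqref{eq:Q} equals
\[
-\sqrt{\frac{4t}\pi}\Per(\Omega)+\frac t2\int H\dd\sigma+t^{3/2}\varrho_1(t),\qquad\liminf_{t\to0}\varrho_1(t)\ge\frac1{3\sqrt\pi}\int(\Lambda^++K-H^2)\dd\sigma,
\]
with $\varrho_1$ bounded.

Write the last term of \eqref{eq:Q} as $t^{3/2}\varrho_2(t)$. Lemma \ref{lem:heat} implies $\|w_s-u_s\|_1\le Cs$, so $\varrho_2$ is bounded by \eqref{eq:L1}. By \eqref{eq:L2} and both claims of Lemma \ref{lem:heat},
\[
t^{3/2}\varrho_2(t)\ge\int_0^t\int H^2z_sg_{t-s}\dd\mm\dd s-Ct^{7/4}=\frac{t^{3/2}}{6\sqrt\pi}\int H^2\dd\sigma+O(t^{7/4}).
\]
In the last step we used \eqref{eq:1d} and $\int H^2(\gamma_x(\rho))J_x(\rho)\dd\sigma=\int H^2\dd\sigma+O(\rho)$. Since $\varrho=\varrho_1+\varrho_2$, the theorem follows.
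\end{proof}

\end{document}
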